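\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{assum}{Assumption}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{Ex}[theo]{Example}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lm}{\lambda_{\max}}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Large deviations for sub-Gaussian Wigner matrices]{Large deviations for the largest eigenvalue of arbitrary sub-Gaussian Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

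\begin{abstract}
We determine the exponential order of the upper tail of the largest eigenvalue of any real or complex Wigner matrix with sub-Gaussian entries. For real identically distributed entries whose log-Laplace transform, divided by $t^2$, has limits at $\pm\infty$, we deduce a large deviation principle with an explicit rate function. This covers all bounded laws, and extends to complex laws invariant under conjugation. Some regularity of the tails is needed: we give a necessary and sufficient condition for the large deviation principle, and construct a sub-Gaussian law for which it fails. The proof is a Lindeberg comparison, which reduces the problem to two scalar variables and a rank one deformation of the Gaussian ensembles.
\end{abstract}

\maketitle

\section{Introduction}

Large deviation principles for Wigner matrices were first obtained for the Gaussian ensembles, from the joint density of the eigenvalues: see \cite{BAG} for the empirical measure and \cite{BDG} for the largest eigenvalue. For stretched exponential tails, deviations come from a few large entries and have a slower speed \cite{BC,Aug}. Sub-Gaussian laws require other ideas. Guionnet and Husson \cite{GH} tilted the matrix by spherical integrals, and showed that the largest eigenvalue obeys the Gaussian large deviation principle if the entries are \emph{sharp} sub-Gaussian, meaning that their Laplace transform is at most the Gaussian one. Their additional concentration hypothesis was removed in \cite{HM,CDG}. For sharp entries, see also \cite{DGH} on variance profiles and \cite{Han} on non-Hermitian matrices.

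Without sharpness the rate depends on the law of the entries. Augeri, Guionnet and Husson \cite{AGH} computed it for symmetric laws in certain ranges of deviations. To our knowledge, the most general result so far is due to Cook, Ducatez and Guionnet \cite{CDG}. They prove a full large deviation principle for real identically distributed entries under three conditions on the log-Laplace transform $\Lambda$: the second derivative $\Lambda''$ is bounded, the ratio $\Lambda(t)/t^2$ has limits at $\pm\infty$, and its supremum over $\R$ equals its supremum over $\R^+$. The last condition already fails for a centered Bernoulli variable with parameter $p>1/2$. Their rate function is a limit of variational problems for restricted spherical integrals.

In this article we remove the first and the third condition, give a closed variational formula for the rate function, and treat complex entries as well. It is then natural to ask whether the large deviation principle holds for \emph{every} sub-Gaussian law. We show that it does not. What survives in full generality, even for entries which are not identically distributed, is an asymptotic formula for the upper tail, and for identically distributed entries this formula decides whether a large deviation principle holds. We do not treat Wishart matrices, nor do we identify the rate of deviations to the left of the edge, which have speed at least $N^2$.

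\subsection{Statement of the results}

Let $\F=\R$ if $\beta=1$ and $\F=\C$ if $\beta=2$. Let $X_N$ be an $N\times N$ self-adjoint matrix with entries $\xi_{i,j}/\sqrt N\in\F$ and largest eigenvalue $\lm(X_N)$. We write $\Lambda_\xi(t)=\ln\E e^{\Re(\bar t\xi)}$, $t\in\F$, and use the same notation for laws. We work under three increasingly strong hypotheses.

\begin{assum}\label{A1}
The $(\xi_{i,j})_{i\le j}$ are independent, with laws which may depend on $i,j,N$. For $i<j$ we have $\E\xi_{i,j}=0$, $\E|\xi_{i,j}|^2=1$, and $\E\xi_{i,j}^2=0$ if $\beta=2$. There is a constant $A$ such that $\E\exp(|\xi_{i,j}|^2/A^2)\le2$ for all $i\le j\le N$.
\end{assum}

\begin{assum}\label{A2}
Assumption \ref{A1} holds, the $\xi_{i,j}$, $i<j$, have a fixed law $\mu$, and the $\xi_{i,i}$ have a fixed law $\nu$.
\end{assum}

We then set $\psi(t)=\Lambda_\mu(t)/|t|^2$ and $\psi(0)=1/(2\beta)$. This function is continuous, nonnegative and bounded.

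\begin{assum}\label{A3}
Assumption \ref{A2} holds, $\mu$ is invariant under complex conjugation if $\beta=2$, and the following limits exist:
$$\psi_\infty(t)=\lim_{r\to+\infty}\psi(rt)\quad(t\in\F\setminus\{0\}),\qquad \psi_d=\lim_{r\to+\infty}\Lambda_\nu(r)/r^2 .$$
\end{assum}

For real entries, Laplace's method shows that these limits exist when $r^{-2}\ln\mu([r,\infty))$, $r^{-2}\ln\mu((-\infty,-r])$ and $r^{-2}\ln\nu([r,\infty))$ have limits in $[-\infty,0)$.

The rate function has a universal part. For $x\ge2$, $\theta\in[0,\infty]$ and real $a,s$, let
$$K_x(\theta)=\frac12\int_\theta^\infty\Big(x-t-\frac1t\Big)_+dt,\qquad k_x(a,s)=\beta K_x\Big(\frac{s\vee\frac12}{(x-a)_+}\Big).$$
In particular $I^{(\beta)}(x):=\beta K_x(0)=\frac\beta2\int_2^x\sqrt{y^2-4}\,dy$ is the rate function of the Gaussian ensembles. For $V\ge0$ and a random variable $Y$ with $\E|Y|^2=1$, we put, with the convention $0/0=0$,
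$$H_Y(s)=\sup_{t\ge0}\{ts-\ln\E e^{t|Y|^2}\},\qquad \cI(x;V,Y)=\inf_{a\ge0,\,s\ge1}\Big\{\frac{a^2}{4V}+H_Y(s)+k_x(a,s)\Big\}.$$

The law of the entries enters through $V$ and $Y$. Let $\mathcal B$ be the set of finite, possibly empty, sequences $u=(u_i)$ in $\F\setminus\{0\}$ with $\|u\|_2\le1$. Let $\xi_1,\xi_2,\dots$ have law $\mu$ and let $\gamma$ be standard Gaussian in $\F$, so that $\E|\gamma|^2=1$, all these variables being independent. For $u\in\mathcal B$, set
$$Y_u=\sum_iu_i\xi_i+\sqrt{1-\|u\|_2^2}\,\gamma,\qquad V(u)=\sup_\rho V(u,\rho),$$
where $\rho$ runs over the finitely supported positive measures on $\F\setminus\{0\}$ of mass $1-\|u\|_2^2$, and
\begin{align*}
V(u,\rho)={}&2\iint\psi(y\bar z)\,d\rho(y)d\rho(z)+4\sum_i|u_i|^2\int\psi_\infty(u_i\bar y)\,d\rho(y)\\
&+2\sum_{i\ne j}|u_i|^2|u_j|^2\psi_\infty(u_i\bar u_j)+\psi_d\sum_i|u_i|^4 .
\end{align*}
In the proof, $u$ lists the coordinates of order one of a sparse unit vector, and $\rho$ describes its other coordinates on the scale $N^{-1/4}$. Our main result is the following.

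\begin{theo}\label{main}
Under Assumption \ref{A3}, $\lm(X_N)$ satisfies a large deviation principle with speed $N$ and good rate function $I_{\mu,\nu}$, which is infinite on $(-\infty,2)$ and is given for $x\ge2$ by
$$I_{\mu,\nu}(x)=\inf_{u\in\mathcal B}\cI\big(x;V(u),Y_u\big).$$
\end{theo}

\begin{Ex}\label{ex}
\begin{enumerate}
\item For the GOE and the GUE, $V(u)=1/\beta$ and $Y_u$ has the law of $\gamma$. Comparing with \cite{BDG} gives $\cI(x;1/\beta,\gamma)=I^{(\beta)}(x)$.
\item For bounded entries, $\psi_\infty$ and $\psi_d$ vanish. Hence $V(u)=V_*(1-\|u\|_2^2)^2$, where $V_*$ is the supremum of $2\iint\psi(y\bar z)d\rho d\rho$ over probability measures $\rho$. If $\sup\psi=\sup_{\R^+}\psi$, then $V_*=2\sup\psi$.
\item In particular, Theorem \ref{main} applies to the centered and normalized adjacency matrix of the Erd\H os--R\'enyi graph $G(N,p)$, and to its opposite, for every $p\in(0,1)$.
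\end{enumerate}
\end{Ex}

We next drop Assumptions \ref{A2} and \ref{A3}. To a unit vector $w\in\F^N$ and a level $L>0$ we attach two scalar variables,
$$a_w=\langle w,X_Nw\rangle,\qquad s_w^L=\sum_{j\notin\supp w}|(X_Nw)_j|^2\,\one_{\{\sqrt N|(X_Nw)_j|\le L\}}.$$
They are independent, and each of them is a sum of independent terms. We define
$$\Gamma_N(x;\delta,L)=\sup_{\|w\|_2=1,\ |\supp w|\le\delta N}\E e^{-Nk_x(a_w,s_w^L)},\qquad I_N(x)=-\frac1N\ln\Gamma_N\Big(x;\frac1{\ln N},\ln N\Big).$$

\begin{theo}\label{general}
Under Assumption \ref{A1}, for every $x>2$,
$$\lim_{N\to\infty}\Big(\frac1N\ln\Pp(\lm(X_N)\ge x)+I_N(x)\Big)=0 .$$
\end{theo}

\begin{theo}\label{criterion}
Under Assumption \ref{A2}, $\lm(X_N)$ satisfies a large deviation principle with speed $N$ if and only if $I_N(x)$ converges for every $x>2$. In this case the rate function $J$ is good, is infinite on $(-\infty,2)$ and equals $\lim I_N$ on $[2,\infty)$. There it is locally Lipschitz and strictly increasing, and $J(x)/x^2$ is nondecreasing.
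\end{theo}

The condition can fail, even with the usual normalization of the diagonal.

\begin{theo}\label{counter}
There is a real symmetric sub-Gaussian law $\mu$ of variance one such that, if $\nu$ is the law of $\sqrt2\,\xi_1$, then $\frac1N\ln\Pp(\lm(X_N)\ge x)$ has no limit for all large $x$. Hence no large deviation principle holds with speed $N$.
\end{theo}

Finally, we identify the Gaussian universality class. For real entries, the necessity of sharpness was proved in \cite{CDG} under technical conditions.

\begin{cor}\label{univ}
Under Assumption \ref{A2}, $\lm(X_N)$ satisfies the large deviation principle of the Gaussian ensembles if and only if
\begin{equation}\label{sharp}
\Lambda_{\xi_{i,j}}(t)\le\frac{|t|^2}{2\beta}\quad(i<j,\ t\in\F),\qquad\limsup_{r\to+\infty}\sup_{i,N}\frac{\Lambda_{\xi_{i,i}}(r)}{r^2}\le\frac1\beta .
\end{equation}
Condition \eqref{sharp} is sufficient under Assumption \ref{A1} alone. This contains the theorems of \cite{GH} on Wigner matrices.
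\end{cor}

\begin{rem}
If $\mu$ has variance one but is not sub-Gaussian, the problem at speed $N$ is trivial. Let $b$ be the first column of $X_N$ with its diagonal entry set to zero. By Cram\'er's theorem, $\Pp(\|b\|_2\ge x+1)=e^{-o(N)}$. Given $b$, with probability tending to one, $X_N(1,1)$ and $\langle b,X_Nb\rangle/\|b\|_2^2$ exceed $-1$, and then $\lm(X_N)\ge\|b\|_2-1$.
\end{rem}

\subsection{Scheme of the proof}

We split the top eigenvector into a sparse part, proportional to a unit vector $w$, and a flat part. The rows indexed by the support of $w$ then act through $a_w$ and the vector $X_Nw$. The remaining block is only tested against flat vectors, so it can be replaced by a Gaussian matrix at a cost $e^{o(N)}$. After this replacement only the norm of $X_Nw$ matters, and a Schur complement leaves a rank one deformation of the GOE or GUE. Its rate $\beta K_x(\theta)$ was computed by Ma\"\i da \cite{Mai}.

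Several ideas are borrowed. The splitting of the eigenvector, the union bound over its sparse part, the separation of scales by pigeonholing and the use of an $N$-dependent rate come from \cite{CDG}. The scale $N^{-1/4}$ already appears in \cite{GH,AGH}. Lindeberg's method was applied to free energies in \cite{CH,Cha}, and to the flat coordinates of spherical spins in \cite{SS}. We need it with multiplicative errors; see \cite{EX} for a comparison of small probabilities near the edge. The pair $(a_w,s_w^L)$ imitates the first step of tridiagonalization \cite{DE}.

From now on Assumption \ref{A1} holds and $x>2$. Unless otherwise stated, $C$ and $c$ denote positive constants depending only on $A$ and $x$, and ``$\eps$ small'' means smaller than such a constant. We use the following facts throughout.

\begin{lemma}\label{lip}
The function $k_x(a,s)$ takes values in $[0,I^{(\beta)}(x)]$ and is nonincreasing in $a$ and $s$. It vanishes if $a\ge x$, or if $a\ge0$ and $s\ge x^2$. It is Lipschitz in $(x,a,s)$ on $[2,x_0]\times\R^2$ for every $x_0$. In particular $0\le I_N\le I^{(\beta)}$, and the $I_N$ are uniformly Lipschitz on $[2,x_0]$.
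\end{lemma}

\begin{proof}
$K_x(\theta)$ is nonincreasing in $\theta$ and vanishes for $\theta\ge x$. For $x\le x_0$ its partial derivatives are bounded by $x_0/2$. The function $x_0\wedge\frac{s\vee1/2}{(x-a)_+}$ is Lipschitz, since $x-a\ge1/(2x_0)$ wherever it is smaller than $x_0$.
\end{proof}

Two standard estimates are proved in Section \ref{sectight}.

\begin{lemma}\label{tight}
There is $c=c(A)>0$ such that $\Pp(\|X_N\|\ge M)\le e^{-cNM^2}$ for all $M\ge1/c$. For every $y<2$ there is $c'>0$ such that $\Pp(\lm(X_N)\le y)\le e^{-c'N^2}$ for large $N$.
\end{lemma}

The core of the article is the following pair of bounds, proved in Sections \ref{seccomp} and \ref{secbounds}.

\begin{prop}\label{upper}
Let $\eps$ be small and $m=\lceil\eps^{-2}\rceil$. For large $N$ and all numbers $1/\eps\le R_0\le\dots\le R_m\le\eps\ln N$,
$$\Pp(\lm(X_N)\ge x)\le e^{C\eps N}\max_{0\le l<m}\Gamma_N(x;R_{l+1}^{-2},R_l/\eps).$$
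\end{prop}

\begin{prop}\label{lower}
Let $\eps$ be small. For large $N$ and all $L\in[1/\eps,\ln N]$,
$$\Pp(\lm(X_N)\ge x)\ge e^{-C\eps N}\,\Gamma_N(x;\eps^2,L).$$
\end{prop}

Since $\Gamma_N$ is nondecreasing in $\delta$ and $L$, Theorem \ref{general} follows by taking all the $R_l$ equal to $\sqrt{\ln N}$ and $L=\ln N$. In Section \ref{secrate} we choose the $R_l$ constant but far apart, and obtain:

\begin{prop}\label{limit}
Under Assumption \ref{A3}, $\frac1N\ln\Pp(\lm(X_N)\ge x)$ converges to $-I_{\mu,\nu}(x)$.
\end{prop}

Theorem \ref{main} is a consequence of Proposition \ref{limit} and Theorems \ref{general} and \ref{criterion}. Theorem \ref{criterion} and Corollary \ref{univ} are proved in Section \ref{secldp}, and Theorem \ref{counter} in Section \ref{seccounter}.

\section{Exponential tightness}\label{sectight}

In this section we prove Lemma \ref{tight}. For unit vectors $u,v$, the variable $\Re\langle u,X_Nv\rangle$ has mean $O(A/\sqrt N)$ and is sub-Gaussian with variance proxy $O(A^2/N)$. A union bound over a $1/4$-net of the sphere gives the first claim.

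For $y<2$, let $F(X)=\frac1N\mathrm{Tr}(X-y)_+$. This function is convex and $N^{-1/2}$-Lipschitz for the Hilbert--Schmidt norm. By Wigner's theorem \cite[Theorem 2.9]{BS}, there is $\eta>0$ such that $\Pp(F(X_N)\ge4\eta)\to1$. Let $X_N'$ have entries $\xi_{i,j}\one_{\{|\xi_{i,j}|\le T\}}/\sqrt N$, with $T$ so large that $\E|\xi_{i,j}|^2\one_{\{|\xi_{i,j}|>T\}}\le\eta^2/2$ for all $i,j,N$. By Bernstein's inequality, $|F(X_N)-F(X_N')|\le\eta$ outside an event of probability $e^{-c_1N^2}$. The median of $F(X_N')$ is therefore at least $3\eta$ for large $N$. Talagrand's inequality for convex Lipschitz functions of bounded independent variables, used as in \cite{GZ}, gives $\Pp(F(X_N')\le\eta)\le4e^{-c_2N^2}$. Since $F(X_N)=0$ when $\lm(X_N)\le y$, the second claim follows.\qed

\section{Comparison with the Gaussian ensembles}\label{seccomp}

\subsection{A multiplicative Lindeberg principle}

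Call $z\in\F^N$ \emph{flat} if $\|z\|_2\le1$ and $\|z\|_\infty\le N^{-9/20}$.

\begin{lemma}\label{lind}
Let $X_N$ and $X_N'$ satisfy Assumption \ref{A1} with the same $\beta$ and $A$, and let $\eps,B>0$. For $N\ge N_0(A,\eps,B)$ the following holds. For every nonempty set $D$ of flat vectors, every bounded $f:D\to\R$ and every $y\in\R$, the function $\Phi(X)=\sup_{z\in D}\{\langle z,Xz\rangle+f(z)\}$ satisfies
$$\Pp(\Phi(X_N)\ge y)\le e^{\eps N}\Pp(\Phi(X_N')\ge y-\eps)+e^{-BN}.$$
\end{lemma}

\begin{proof}
Choose $M$ with $\Pp(\|X_N\|>M)\le e^{-(B+1)N}$, and $\eta<1$ with $(4M+1)\eta\le\eps/2$. Cover the unit ball by at most $(3/\eta)^{\beta N}$ balls of radius $\eta$. In each ball meeting $D$, pick a point of $D$ where $f$ is within $\eta$ of its supremum on that ball. Let $D_0$ be the set of these points and $\Phi_0\le\Phi$ the corresponding maximum. Then $\Phi(X)\le\Phi_0(X)+\eps/2$ when $\|X\|\le M$. Choose $\kappa=\kappa(A,\eps,B)$ with $(3/\eta)^{\beta}e^{-\kappa\eps/2}\le e^{-(B+1)}$, and put
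$$Z(X)=\sum_{z\in D_0}\exp\big\{\kappa N\big(\langle z,Xz\rangle+f(z)-y+\eps/2\big)\big\},\qquad\varphi=\frac Z{1+Z}.$$
We have $\varphi\ge1/2$ on $\{\Phi_0\ge y-\eps/2\}$, and $\varphi\le e^{-(B+1)N}$ on $\{\Phi<y-\eps\}$. It is thus enough to prove that
\begin{equation}\label{swap}
\E\varphi(X_N)\le e^{O(N^{4/5})}\,\E\varphi(X_N'),
\end{equation}
with a constant depending only on $A$ and $\kappa$.

Freeze all entries but one, and view $Z$ and $\varphi$ as functions of $\xi=\xi_{i,j}$. Then $Z$ is a positive combination of exponentials of real linear forms in $\xi$. By flatness, these forms have norm at most $\zeta=2\kappa N^{-2/5}$. Along any line, therefore, $|Z^{(p)}|\le\zeta^pZ$. Differentiating $\varphi=1-(1+Z)^{-1}$ gives $|\varphi'|\le\zeta\varphi$ and $|\varphi'''|\le13\zeta^3\varphi$. Hence
$$e^{-\zeta|\xi|}\le\frac{\varphi(\xi)}{\varphi(0)}\le e^{\zeta|\xi|},\qquad|\varphi(\xi)-P(\xi)|\le3\zeta^3|\xi|^3e^{\zeta|\xi|}\varphi(0),$$
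where $P$ is the Taylor polynomial of degree two at the origin. The first bound shows that $\E\varphi(\xi_{i,j})$ and $\E\varphi(\xi_{i,j}')$ both equal $(1+O(\zeta))\varphi(0)$. If $i<j$, the first two moments agree, and the second bound shows that their ratio is $1+O(\zeta^3)$. Replacing the entries one at a time costs a factor $\exp O(N\zeta+N^2\zeta^3)$, which is \eqref{swap}.
\end{proof}

\subsection{Bordered matrices}

Let $G_n$ be an $n\times n$ matrix from the GOE if $\beta=1$ and from the GUE if $\beta=2$, with off-diagonal variance $1/n$. Enlarging $A$ if necessary, it satisfies Assumption \ref{A1}. Let $e$ be a unit vector and $g(y)=(y-\sqrt{y^2-4})/2$. We recall \cite[Theorem 3.2]{Mai}, with $\theta$ and the eigenvalues multiplied by $\sqrt{2/\beta}$. The case $\theta=0$ goes back to \cite{BDG}.

\begin{theo}\label{maida}
Let $\theta\ge0$, and let $x_\theta=2$ if $\theta\le1$ and $x_\theta=\theta+1/\theta$ otherwise. Then $\lm(G_n+\theta ee^*)$ satisfies a large deviation principle with speed $n$ and a good rate function which is infinite on $(-\infty,2)$ and equals $\frac\beta2\int_{x_\theta}^y\big(1/g(z)-\theta\vee g(z)\big)dz$ at $y\ge2$.
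\end{theo}

Since $\{t>0:t+1/t<z\}=(g(z),1/g(z))$, Fubini's theorem shows that this rate equals $\beta K_y(\theta)$ for $y\ge x_\theta$. For $y\le x_\theta$ we have $K_y(\theta)=0$. Hence
\begin{equation}\label{gauss}
\lim_{n\to\infty}\frac1n\ln\Pp(\lm(G_n+\theta ee^*)\ge y)=-\beta K_y(\theta),\qquad y>2 .
\end{equation}
Both sides are monotone in $y$ and $\theta$, and the limit is continuous and vanishes for $\theta\ge y$. So the convergence is uniform for $\theta\ge0$ and $y$ in a compact subset of $(2,\infty)$.

For $U\subset\{1,\dots,N\}$, $a\in\R$ and $b\in\F^U\subset\F^N$, let
$$\Phi_{U,a,b}(X)=\max\big\{|\alpha|^2a+2\Re(\bar\alpha\langle b,z\rangle)+\langle z,Xz\rangle\big\},$$
where the maximum is over $\alpha\in\F$ and flat $z\in\F^U$ with $|\alpha|^2+\|z\|_2^2\le1$. This depends only on the $U\times U$ block of $X$. Maximizing first over $\alpha$ shows that it has the form considered in Lemma \ref{lind}.

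\begin{prop}\label{border}
Let $\eps$ be small. For large $N$, uniformly in $U,a,b$, and with $s=\|b\|_2^2$:
\begin{enumerate}
\item $\Pp(\Phi_{U,a,b}(X_N)\ge x-\eps)\le e^{-N(k_x(a,s)-C\eps)}$.
\item If $|U|\ge(1-\eps)N$, $s\ge1/2$ and $\|b\|_\infty\le N^{-1/2}\ln N$, then
$$\Pp(\Phi_{U,a,b}(X_N)\ge x)\ge e^{-N(k_x(a,s)+C\eps)}.$$
\end{enumerate}
\end{prop}

\begin{proof}
Write $\Phi=\Phi_{U,a,b}$. We apply Lemma \ref{lind} with $B=I^{(\beta)}(x)+1$, so that its additive error is negligible. It then suffices to prove the same bounds for $\Pp(\Phi(G_N)\ge y)$, with $y=x-2\eps$ in (1) and $y=x+\eps$ in (2). For a self-adjoint $W$, let $\widehat W=\left(\begin{smallmatrix}a&b^*\\b&W\end{smallmatrix}\right)$. If $a<y$, maximizing the quadratic form of $\widehat W-y$ over the first coordinate gives
\begin{equation}\label{schur}
\lm(\widehat W)\ge y\iff\lm\Big(W+\frac{bb^*}{y-a}\Big)\ge y .
\end{equation}

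(1) If $a\ge y$, then $k_x(a,s)\le C\eps$ and there is nothing to prove. Otherwise, $\Phi(G_N)\ge y$ implies $\lm(\widehat G_N)\ge y$. By \eqref{schur} and \eqref{gauss}, this has probability at most $e^{-N(k_y(a,s)-\eps)}$. We conclude by Lemma \ref{lip}.

(2) Let $n=|U|$ and let $W$ be the $U\times U$ block of $G_N$, which has the law of $\sqrt{n/N}\,G_n$. Let $O$ be an independent Haar distributed isometry of $\F^U$ fixing $b$, so that $OWO^*$ has the law of $W$. Condition on $W$. If $(\alpha,z)$ is a top unit eigenvector of $\widehat W$, then $(\alpha,Oz)$ is one of $\widehat{OWO^*}$. The component of $Oz$ along $b$ has coordinates bounded by $\sqrt2N^{-1/2}\ln N$. The other component is uniform on a sphere of radius at most one in $b^\perp$, so each of its coordinates exceeds $N^{-9/20}/2$ with probability at most $4e^{-cN^{1/10}}$. Thus $Oz$ is flat with probability at least $1/2$, and
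$$\Pp(\Phi(G_N)\ge y)\ge\tfrac12\,\Pp(\lm(\widehat W)\ge y).$$
The last probability is one if $a\ge y$. Otherwise, by \eqref{schur}, it is at least
$$\Pp\big(\lm(G_n+\theta ee^*)\ge y\sqrt{N/n}\big),\qquad\theta=\frac s{y-a}.$$
As $y\sqrt{N/n}\le x+C\eps$, the claim follows from \eqref{gauss} and the Lipschitz bounds on $K$ and $k$.
\end{proof}

\section{Large deviation upper and lower bounds}\label{secbounds}

Fix $M$ such that $\Pp(\|X_N\|>M)\le e^{-N(I^{(\beta)}(x)+1)}$. This probability is negligible compared with $\E e^{-Nk_x(a_w,s_w^L)}\ge e^{-NI^{(\beta)}(x)}$.

\subsection{Proof of Proposition \ref{upper}}

For each nonempty $S\subset\{1,\dots,N\}$, fix an $\eps$-net of the unit sphere of $\F^S$ with at most $(3/\eps)^{\beta|S|}$ points. Suppose that $\|X_N\|\le M$ and $\lm(X_N)\ge x$, and let $v$ be a top unit eigenvector. The $m$ sets $\{i:R_l<\sqrt N|v_i|\le R_{l+1}\}$ are disjoint, so on one of them $v$ has norm at most $\eps$. For this $l$, put $\delta=R_{l+1}^{-2}\le\eps^2$ and $L=R_l/\eps$.

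Let $S$ index the $\lfloor\delta N\rfloor$ largest coordinates of $v$ in modulus. Outside $S$ we have $\sqrt N|v_i|\le R_{l+1}$. Let $\alpha=\|v_S\|_2$, and let $w$ be a point of the net within $\eps$ of $v_S/\alpha$. Let $z$ be the restriction of $v$ to $\{i\notin S:\sqrt N|v_i|\le R_l\}$. Then $z$ is flat, $\alpha^2+\|z\|_2^2\le1$ and $\|v-\alpha w-z\|_2\le2\eps$. Therefore
$$\alpha^2a_w+2\alpha\Re\langle X_Nw,z\rangle+\langle z,X_Nz\rangle\ge x-4M\eps .$$
Let $b$ be the restriction of $X_Nw$ to $\{j\notin S:\sqrt N|(X_Nw)_j|\le L\}$. This discards at most $M^2N/L^2$ indices outside $S$, and on these indices $z$ has norm at most $MR_l/L=M\eps$. Hence $|\langle X_Nw-b,z\rangle|\le M^2\eps$, and
\begin{equation}\label{event}
\Phi_{S^c,a_w,b}(X_N)\ge x-(4M+2M^2)\eps .
\end{equation}

Now fix a deterministic triple $(l,S,w)$. The pair $(a_w,b)$ is independent of the $S^c\times S^c$ block of $X_N$, and $\|b\|_2^2\le s_w^L$. By Proposition \ref{border}(1), the event \eqref{event} has probability at most
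$$e^{C\eps N}\,\E e^{-Nk_x(a_w,\|b\|_2^2)}\le e^{C\eps N}\,\Gamma_N(x;\delta,L).$$
For each $l$ there are at most $(e/\delta)^{\delta N}(3/\eps)^{\beta\delta N}\le e^{C\eps N}$ pairs $(S,w)$. A union bound completes the proof.\qed

\subsection{Proof of Proposition \ref{lower}}

Let $w$ be a unit vector whose support $S$ has at most $\eps^2N$ elements. Let $U=\{j\notin S:\sqrt N|(X_Nw)_j|\le L\}$ and let $b$ be the restriction of $X_Nw$ to $U$, so that $\|b\|_2^2=s_w^L$. Testing $X_N$ on the vectors $\alpha w+z$, $z\in\F^U$, shows that $\Phi_{U,a_w,b}(X_N)\ge x$ implies $\lm(X_N)\ge x$.

Condition on the rows indexed by $S$. They determine $U$, $a_w$ and $b$. If $\|X_Nw\|_2\le M$, then $|U|\ge(1-\eps^2-M^2\eps^2)N\ge(1-\eps)N$. Proposition \ref{border}(2) therefore gives
$$\Pp(\lm(X_N)\ge x)\ge e^{-C\eps N}\Big(\E\big[e^{-Nk_x(a_w,s_w^L)}\one_{\{s_w^L\ge1/2\}}\big]-\Pp(\|X_N\|>M)\Big).$$
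The variables $\sqrt N(X_Nw)_j$, $j\notin S$, are independent, with variance one and bounded fourth moments. So $s_w^L$ has mean at least $1-C\eps^2$ and variance at most $C/N$, whence $\Pp(s_w^L\ge1/2)\ge1/2$. Since $a_w$ and $s_w^L$ are independent and $e^{-Nk_x(a,s)}$ is nondecreasing in $s$, the expectation above is at least $\frac12\E e^{-Nk_x(a_w,s_w^L)}$. It remains to take the supremum over $w$.\qed

\section{Identification of the rate function}\label{secrate}

In this section we prove Proposition \ref{limit}. By independence, for $t\ge0$,
\begin{equation}\label{mgf}
\ln\E e^{Nta_w}=\sum_{i<j}\Lambda_{\xi_{i,j}}(2t\sqrt Nw_i\bar w_j)+\sum_i\Lambda_{\xi_{i,i}}(t\sqrt N|w_i|^2).
\end{equation}
Under Assumption \ref{A3}, invariance under conjugation has two consequences. The first sum equals $2Nt^2\sum_{i\ne j}|w_i|^2|w_j|^2\psi(2t\sqrt Nw_i\bar w_j)$, and the variables $\sqrt N(X_Nw)_j$, $j\notin\supp w$, are independent copies of $\sum_iw_i\xi_i$.

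\subsection{The upper bound}

Let $\eps\in(0,1)$ and $\Theta=I^{(\beta)}(x)/\eps$. The first lemma needs only Assumption \ref{A1}.

\begin{lemma}\label{laplace}
Let $w$ be a unit vector, $L>0$, $V\ge0$ and $\E|Y|^2=1$. Suppose that for all $t\in[0,\Theta]$,
\begin{align}
\E e^{Nta_w}&\le e^{N(t^2V+\eps)},\label{Ha}\\
\E e^{Nts_w^L}&\le\big(e^\eps\,\E e^{t|Y|^2}\big)^N.\label{Hs}
\end{align}
Then $\E e^{-Nk_x(a_w,s_w^L)}\le e^{-N(\cI(x;V,Y)-C\eps)}$ for $N\ge N_0(x,\eps)$.
\end{lemma}

\begin{proof}
Let $B=I^{(\beta)}(x)$. If $\varphi$ is concave on $\R^+$ and $\varphi(0)=0$, then $\sup_{t\le\Theta}(\varphi(t)+\eps t)\ge B\wedge\sup\varphi$. Indeed, if $\varphi(\Theta)\ge0$ we take $t=\Theta$, and otherwise $\varphi$ is negative beyond $\Theta$. Chebyshev's inequality thus gives, for $a\ge0$ and $s\ge1$,
$$\Pp(a_w\ge a+\eps)\le e^{-N(B\wedge\frac{a^2}{4V}-\eps)},\qquad\Pp(s_w^L\ge s+\eps)\le e^{-N(B\wedge H_Y(s)-\eps)}.$$
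Let $\hat a$ be the largest point of $\eps\mathbb Z\cap[0,x+\eps]$ with $\hat a+\eps\le a_w$, or $0$ if there is none. Let $\hat s$ be the largest point of $(1+\eps\mathbb Z)\cap[1,x^2+\eps]$ with $\hat s+\eps\le s_w^L$, or $1$ if there is none. The two bounds above also hold for $\Pp(\hat a=a)$ and $\Pp(\hat s=s)$, trivially so at $a=0$ and $s=1$ because $H_Y(1)=0$.

Either $k_x(\hat a,\hat s)=0$, or $a_w\le\hat a+2\eps$ and $s_w^L\le\hat s+2\eps$. In both cases $k_x(a_w,s_w^L)\ge k_x(\hat a,\hat s)-C\eps$. We sum over the finitely many values of the independent pair $(\hat a,\hat s)$, and use that $\cI(x;V,Y)\le k_x(0,1)\le B$.
\end{proof}

For $\eta>0$, let $S_\eta=\{i:|w_i|>\eta\}$ and $u=(w_i)_{i\in S_\eta}\in\mathcal B$.

\begin{lemma}\label{hyp}
Suppose that Assumption \ref{A2} holds, with $\mu$ invariant under conjugation. Given $\eps$ and $L$, for all small enough $\eta$:
\begin{enumerate}
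\item Every unit vector $w$ satisfies \eqref{Hs} with $Y=Y_u$.
\item Under Assumption \ref{A3}, there is $\delta>0$ such that, for large $N$, every unit vector $w$ with $|\supp w|\le\delta N$ satisfies \eqref{Ha} with $V=V(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a smooth compactly supported $\chi$ with $|y|^2\one_{\{|y|\le L\}}\le\chi(y)\le|y|^2$. The third derivatives of $e^{t\chi}$ are bounded in terms of $L$ and $\Theta$. In $\E\exp(t\chi(\sum w_i\xi_i))$, replace the $\xi_i$, $i\notin S_\eta$, one at a time by independent copies of $\gamma$. The total error is $O(\sum_{i\notin S_\eta}|w_i|^3)=O(\eta)$, and the sum becomes a copy of $Y_u$. As $\E e^{t\chi(Y_u)}\ge1$, we get $\E\exp(t\chi(\sum w_i\xi_i))\le e^\eps\E e^{t|Y_u|^2}$ for small $\eta$. This gives \eqref{Hs}.

(2) Let $t\in(0,\Theta]$ and $\eps'>0$. The convex functions $\tau\mapsto\Lambda_\mu(r\tau)/r^2$ converge pointwise as $r\to\infty$, hence locally uniformly. So there is $T$ such that $|\psi(\tau)-\psi_\infty(\tau)|\le\eps'$ for $|\tau|\ge T$. We bound the terms of \eqref{mgf}, divided by $N$, using the measure
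$$\rho=\sum_{j\in\supp w\setminus S_\eta}|w_j|^2\,\delta_{\sqrt{2t}N^{1/4}w_j}.$$

The pairs with $i,j\notin S_\eta$ contribute at most $2t^2\iint\psi(y\bar z)d\rho d\rho$.

For the pairs with an index in $S_\eta$, say $i$, we replace $\psi$ by $\psi_\infty$, which produces the second and third terms of $t^2V(u,\rho)$. The error in $\psi$ is at most $\eps'$ unless $|w_j|<T/(2t\eta\sqrt N)$. These exceptional $j$ satisfy $\sum|w_j|^2\le\delta T^2/(2t\eta)^2$.

On the diagonal, convexity gives $\Lambda_\nu(r)\le(\psi_d+\eps')r^2+C_{\eps'}r$ for $r\ge0$, and we have $\sum_{i\notin S_\eta}|w_i|^4\le\eta^2$. Altogether,
$$\frac1N\ln\E e^{Nta_w}\le t^2V(u,\rho)+C\Theta^2(\eps'+\eta^2)+C\delta T^2\eta^{-2}+C_{\eps'}\Theta N^{-1/2}.$$
We choose $\eps'$ and $\eta$ small, then $\delta$ small, then $N$ large.
\end{proof}

Now let $R_0=1/\eps$. Given $R_l$, let $\delta_l$ be provided by Lemma \ref{hyp} for $L=R_l/\eps$, and put $R_{l+1}=R_l\vee\delta_l^{-1/2}$. These numbers do not depend on $N$. By Lemma \ref{laplace}, each $\Gamma_N(x;R_{l+1}^{-2},R_l/\eps)$ is at most $e^{-N(I_{\mu,\nu}(x)-C\eps)}$ for large $N$. Proposition \ref{upper} then gives the upper bound in Proposition \ref{limit}.

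\subsection{The lower bound}

\begin{lemma}\label{cramer}
Suppose that Assumption \ref{A2} holds, with $\mu$ invariant under conjugation. Let $w=w^N$ be unit vectors with $|\supp w|=o(N)$ such that $\sum w_i\xi_i$ converges in law to $Y$. Let $s\ge1$ with $H_Y(s)<\infty$, and let $\eps>0$. There are arbitrarily large $L$ such that
$$\liminf_{N\to\infty}\frac1N\ln\Pp(s_w^L\ge s-\eps)\ge-H_Y(s)-\eps .$$
\end{lemma}

\begin{proof}
If $\Pp(|Y|=L)=0$, then $\frac1N\ln\E e^{Nts_w^L}$ converges for every real $t$ to the smooth function $\ell_L(t)=\ln\E\exp(t|Y|^2\one_{\{|Y|\le L\}})$. By the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DZ}, the liminf is at least $-\sup_{t\ge0}\varphi_L(t)$, where $\varphi_L(t)=t(s-\eps/2)-\ell_L(t)$.

As $L\to\infty$, the concave functions $\varphi_L$ decrease on $\R^+$ to a limit which is at most $H_Y(s)-\eps t/2$. Hence there is $t_1>0$ such that, for large $L$, $\varphi_L(t_1)<0$, and the supremum of $\varphi_L$ is attained in $[0,t_1]$. The compact sets $\{t\in[0,t_1]:\varphi_L(t)\ge H_Y(s)+\eps\}$ decrease to the empty set, so they are empty for large $L$.
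\end{proof}

Fix $u\in\mathcal B$, $a\ge0$ and $s\ge1$ such that $a^2/(4V)+H_{Y_u}(s)$ is finite, where $V=V(u)$. Let $t_0=a/(2V)$ if $a>0$, and $t_0=1$ otherwise. Take an admissible measure $\rho=\sum_lr_l\delta_{y_l}$ with $t_0^2V(u,\rho)\ge t_0^2V-\eps'$, where $\eps'$ is chosen below. Consider the vector whose nonzero coordinates are the $u_i$ and, for each $l$,
\begin{equation}\label{blocks}
\big\lfloor2t_0r_l\sqrt N/|y_l|^2\big\rfloor\quad\text{consecutive coordinates equal to}\quad\frac{y_l}{\sqrt{2t_0}\,N^{1/4}}.
\end{equation}
Its norm tends to one, and we let $w$ be its normalization. Then $|\supp w|=O(\sqrt N)$, and $\sum w_i\xi_i$ converges in law to $Y_u$ by the central limit theorem. By \eqref{mgf}, for every $t>0$,
$$\frac1N\ln\E e^{Nta_w}\longrightarrow F(t):=t^2V(u,\rho_t),$$
where $\rho_t$ is the image of $\rho$ under $y\mapsto\sqrt{t/t_0}\,y$. Thus $F(t)\le t^2V$ for all $t>0$, while $F(t_0)\ge t_0^2V-\eps'$.

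Suppose that $a>0$. Put $h=\min(t_0/2,\eps/(2V))$ and $\eps'=h\eps/4$, and let $Q$ be the probability measure with density proportional to $e^{Nt_0a_w}$. Since $F(t_0\pm h)-F(t_0)\le\pm ha+h^2V+\eps'$, Chebyshev's inequality gives
$$Q(|a_w-a|>\eps)\le2e^{N(h^2V+\eps'-h\eps+o(1))}\longrightarrow0 .$$
Undoing the change of measure,
$$\liminf_{N\to\infty}\frac1N\ln\Pp(a_w\ge a-\eps)\ge F(t_0)-t_0(a+\eps)\ge-\frac{a^2}{4V}-2t_0\eps .$$
If $a=0$, the resulting bound holds for any choice of $\rho$, because $a_w\to0$ in probability.

Take $L\ge1/\eps$ as in Lemma \ref{cramer}. By independence and monotonicity, for large $N$,
$$\Gamma_N(x;\eps^2,L)\ge\Pp(a_w\ge a-\eps)\,\Pp(s_w^L\ge s-\eps)\,e^{-Nk_x(a-\eps,s-\eps)}.$$
We apply Proposition \ref{lower} and let $N\to\infty$, then $\eps\to0$. Optimizing over $u$, $a$ and $s$ completes the proof of Proposition \ref{limit}.\qed

\section{Proof of Theorem \ref{criterion} and Corollary \ref{univ}}\label{secldp}

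\begin{lemma}\label{tails}
Let $J$ be continuous and strictly increasing on $[2,\infty)$, with $J(2)=0$ and $J(+\infty)=+\infty$. If $I_N(x)\to J(x)$ for all $x>2$, then $\lm(X_N)$ satisfies a large deviation principle with speed $N$ and good rate function $J$, extended by $+\infty$ on $(-\infty,2)$.
\end{lemma}

\begin{proof}
Theorem \ref{general} and Lemma \ref{tight} give the upper bound for closed sets, and show that $\lm(X_N)\to2$ in probability. For $2<x<y$, we have $\Pp(x\le\lm(X_N)<y)=e^{-N(J(x)+o(1))}$, because $J(y)>J(x)$. This gives the lower bound for open sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that $I_N\to J$ on $(2,\infty)$. By Lemma \ref{lip}, $J$ extends to a locally Lipschitz function on $[2,\infty)$ with $J(2)=0$. By the Hoeffding and Bernstein inequalities, $\Pp(a_w\ge1/8)+\Pp(s_w^L\ge5/4)\le e^{-cN}$ for large $N$, uniformly in $w$ and $L$. Outside these two events, $k_x(a_w,s_w^L)\ge\beta K_x(2/3)$. Hence $J(x)\ge c\wedge\beta K_x(2/3)>0$ for $x>2$.

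Let $2<y<x$, $p\in(y^2/x^2,1)$ and $n=\lfloor pN\rfloor$. The upper left $n\times n$ block of $X_N$ has the law of $\sqrt{n/N}\,X_n$. So $\Pp(\lm(X_N)\ge y)\ge\Pp(\lm(X_n)\ge x)$ for large $N$, and $J(y)\le pJ(x)$ by Theorem \ref{general}. Letting $p$ decrease to $y^2/x^2$ shows that $J(x)/x^2$ is nondecreasing. Thus $J$ is strictly increasing and unbounded, and Lemma \ref{tails} applies.

Conversely, suppose that a large deviation principle holds with some rate function $J$. For $2<x<y\le x+1$, Theorem \ref{general} and Lemma \ref{lip} give
$$\limsup_NI_N(x)\le\inf_{(x,\infty)}J\le\inf_{[y,\infty)}J\le\liminf_NI_N(y)\le\liminf_NI_N(x)+C(y-x).$$
Letting $y$ decrease to $x$ shows that $I_N(x)$ converges.
\end{proof}

\begin{proof}[Proof of Corollary \ref{univ}]
Assume \eqref{sharp}. For every $\eps'>0$ we have $\Lambda_{\xi_{i,i}}(r)\le(1/\beta+\eps')r^2+C_{\eps'}r$ on $\R^+$. So \eqref{mgf} gives \eqref{Ha} with $V=1/\beta$, for all $w$ and large $N$. Each $Y=\sqrt N(X_Nw)_j$, $j\notin\supp w$, satisfies $\Lambda_Y(\tau)\le|\tau|^2/(2\beta)$. Therefore
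\begin{equation}\label{HS}
\E e^{t|Y|^2}=\E\exp\Lambda_Y(\sqrt{2\beta t}\,\gamma)\le\E e^{t|\gamma|^2},\qquad t\ge0,
\end{equation}
which gives \eqref{Hs} with $\gamma$ in place of $Y$. By Lemma \ref{laplace} and Example \ref{ex}(1), $\liminf I_N\ge I^{(\beta)}$. Since $I_N\le I^{(\beta)}$, Lemma \ref{tails} applies with $J=I^{(\beta)}$.

Conversely, suppose that the Gaussian principle holds. By Varadhan's lemma and Lemma \ref{tight},
\begin{equation}\label{varadhan}
\lim_{N\to\infty}\frac1N\ln\E e^{Nt\lm(X_N)}=\sup_{x\ge2}\{tx-I^{(\beta)}(x)\}=\frac{t^2}\beta+O(\ln t)\qquad(t\to\infty).
\end{equation}
We compare this with $\lm(X_N)\ge a_w$. If $w$ is a coordinate vector, we get that $\limsup_N\Lambda_\nu(t\sqrt N)/N\le t^2/\beta+O(\ln t)$. Since $\Lambda_\nu$ is nondecreasing on $\R^+$ up to a linear term, the left side equals $t^2\limsup_{r\to\infty}\Lambda_\nu(r)/r^2$. The second condition in \eqref{sharp} follows.

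Suppose now that $\psi(\tau)>1/(2\beta)$ for some $\tau$. Build $w$ as in \eqref{blocks}, with $u$ empty, $t_0=t$, and two blocks: first $(r_1,y_1)=(1-r,y)$ with $y>0$, then $(r_2,y_2)=(r,\bar\tau/y)$. By \eqref{mgf} and $\psi\ge0$,
$$\liminf_{N\to\infty}\frac1N\ln\E e^{Nta_w}\ge t^2\big(2(1-r)^2\psi(y^2)+4r(1-r)\psi(\tau)\big).$$
The coefficient of $t^2$ exceeds $1/\beta$ if $r$, and then $y$, are small enough. This contradicts \eqref{varadhan} for large $t$.
\end{proof}

\section{Proof of Theorem \ref{counter}}\label{seccounter}

Here $\beta=1$. Let $\tau_l=l!$ and $q_l=l^{-1}e^{-\tau_l^2/4}$. For $l\ge l_0$, the law $\mu$ puts mass $q_l$ at each of $\pm\tau_l$. The remaining mass is shared equally between $\pm\sigma$, where $\sigma\le1$ is chosen so that the variance is one. For $l_0$ large enough,
\begin{equation}\label{mu}
\Lambda_\mu(t)\le t^2\quad(t\in\R),\qquad\E e^{\xi_1^2/4}=\infty .
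\end{equation}
The second property is the divergence of $\sum1/l$. For the first, if $|t|\le1$, then $\E e^{t\xi_1}\le e^{t^2/2}+2t^2\sum_lq_l\cosh\tau_l\le e^{t^2}$. If $|t|\ge1$, then
$$\E e^{t\xi_1}\le e^{t^2/2}+\frac2{l_0}e^{t^2}\sum_le^{-(\tau_l/2-|t|)^2}\le e^{t^2}.$$
We compare two sequences of dimensions, according to whether $\mu$ has an atom of order $\sqrt N$.

\subsection{Dimensions with no atom of order $\sqrt N$}

Let $N=\tau_l\tau_{l+1}$. If $|t|=O(\sqrt N)$, then $|t|\le\tau_{l+1}/8$ for large $l$, and so $\Lambda_\mu(t)\le|t|\tau_l+1=o(N)$. In the notation of Lemma \ref{hyp}, put $r=\|u\|_2^2$. At most $\eta^{-4}$ terms of \eqref{mgf} have all their indices in $S_\eta$, and each of them is $o(N)$. We bound the other terms by \eqref{mu}, and obtain \eqref{Ha} with $V=2(1-r^2)$ for large $l$, uniformly in $w$.

Moreover $\Lambda_{Y_u}(t)\le(1+r)t^2/2$. As in \eqref{HS}, this gives $H_{Y_u}(s)\ge H_\gamma(s/(1+r))$. We apply Lemma \ref{hyp}(1), Lemma \ref{laplace} and Proposition \ref{upper} with all thresholds equal to $1/\eps$. Along this sequence of dimensions,
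$$\limsup\frac1N\ln\Pp(\lm(X_N)\ge x)\le-\inf_{r\in[0,1],\,a\ge0,\,s\ge1}\mathcal E,$$
where
$$\mathcal E=\frac{a^2}{8(1-r^2)}+H_\gamma\Big(\frac s{1+r}\Big)+k_x(a,s).$$

We claim that there is a constant $C_0$ such that $\inf\mathcal E\ge x^2/8-C_0$ for all large $x$. If not, there is a sequence of parameters with $x\to\infty$ and $\mathcal E-x^2/8\to-\infty$. Then $a<x$, and we set $\theta=s/(x-a)$. Passing to a subsequence, $a/x\to1-p$ and $1\wedge(\theta/x)\to1-q$, with $p,q\in[0,1]$. It follows that $s/x^2\ge p(1-q)-o(1)$ and $K_x(\theta)/x^2\to q^2/4$. Since
\begin{equation}\label{Hgamma}
H_\gamma(y)\ge ty+\tfrac12\ln(1-2t)\qquad\text{for all }t\in[0,1/2),
\end{equation}
and $1+r\le2$, we obtain
$$\frac18\ge\liminf\frac{\mathcal E}{x^2}\ge\frac{(1-p)^2}8+\frac{p(1-q)}4+\frac{q^2}4=\frac{1+(p-q)^2+q^2}8 .$$
Hence $p=q=0$, and the first term of $\mathcal E$ then forces $r\to0$. So eventually $r\le1/10$ and $\theta\ge9x/10$. The latter gives $a^2\ge x^2-2xs/\theta\ge x^2-20s/9$. The former, with $t=2/5$ in \eqref{Hgamma}, gives $H_\gamma(s/(1+r))\ge s/3-1$. Thus $\mathcal E\ge x^2/8-5s/18+s/3-1\ge x^2/8-1$, a contradiction.

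\subsection{Dimensions with an atom of order $\sqrt N$}

By \eqref{mu} and convex duality, $\sup_s\{s/4-H_{\xi_1}(s)\}=\infty$. Fix $s\ge1$ with $s/4-H_{\xi_1}(s)\ge C_0+2$. For large $x$, let $a=x-s/x$, so that $k_x(a,s)=K_x(x)=0$. Take $N=\lfloor2\tau_l^2/a^2\rfloor$ and let $w$ be the first coordinate vector. Then
$$\Pp(a_w\ge a)\ge\Pp(\xi_{1,1}=\sqrt2\,\tau_l)=q_l=e^{-N(a^2/8+o(1))}.$$
By Lemma \ref{cramer} with $Y=\xi_1$ and Proposition \ref{lower}, along these dimensions,
$$\liminf\frac1N\ln\Pp(\lm(X_N)\ge x)\ge-\frac{a^2}8-H_{\xi_1}(s)\ge-\frac{x^2}8+C_0+2-\frac{s^2}{8x^2}.$$
For large $x$ this exceeds $-x^2/8+C_0$, the upper bound found along the first sequence. So the limit does not exist. By Theorems \ref{general} and \ref{criterion}, there is no large deviation principle with speed $N$.\qed

\end{document}
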